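# The extremal function for clique immersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum number of edges in an $n$-vertex graph with no $K_t$-immersion is $(1+o_t(1))\big((t-2)n-\binom{t-1}{2}\big)$, uniformly for $n\ge t$. The same holds for strong immersions. So the average degree that forces a $K_t$-immersion is $(2+o(1))t$. We deduce that graphs with no strong $K_t$-immersion are $(3/2+o(1))t$-colourable, improving the bound $3.54t+4$ of Gauthier, Le and Wollan. We also answer a question of Dvořák and Yepremyan in the negative: for large $t$, even minimum degree $1.02t$ does not force a $K_t$-immersion.

## 1. Introduction

Graphs are finite and simple. An *immersion* of $F$ in $G$ maps the vertices of $F$ to distinct *branch vertices* of $G$, and the edges of $F$ to pairwise edge-disjoint paths joining the corresponding branch vertices. It is *strong* if no branch vertex is internal to one of these paths.

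Following Letzter's survey [15], let $\operatorname{imm}(t)$ be the least average degree that forces a $K_t$-immersion. Determining it is the immersion analogue of Mader's extremal problems for minors and subdivisions. The analogue of Hadwiger's conjecture says that chromatic number $t$ forces a $K_t$-immersion. It is due to Lescure and Meyniel [14] for strong immersions, and to Abu-Khzam and Langston [1] for immersions.

### Previous results

- DeVos, Dvořák, Fox, McDonald, Mohar and Scheide [5] proved that minimum degree $200t$ forces a strong $K_t$-immersion. Dvořák and Yepremyan [6] improved this to $11t+7$.
- Gauthier, Le and Wollan [8] proved that minimum degree $7t+7$, or chromatic number $3.54t+4$, forces a $K_t$-immersion. This gives $\operatorname{imm}(t)\le 14t+14$. To our knowledge, these and [6] were the best general bounds.
- Examples of Seymour, of [5], and of Collins and Heenehan [2] show that minimum degree $t-1$ does not suffice for $t\ge8$. Dvořák and Yepremyan [6] asked whether minimum degree $t$ always suffices; see also [15].
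- Sharp results were known for special classes. Liu, Wang and Yang [16] showed that average degree $(1+o(1))t$ suffices if a fixed bipartite subgraph is forbidden. Dahlke [3] and Deng and Wu [4] proved the colouring conjectures for independence number two.

### New results

Join a clique on $t-2$ vertices completely to an independent set on $n-t+2$ vertices. This graph has $(t-2)n-\binom{t-1}2$ edges. It has no $K_t$-immersion, since only $t-2$ vertices have degree at least $t-1$. We show that it is asymptotically extremal for every $n$.

**Theorem 1.** *For every $\varepsilon>0$ there is $t_0$ such that, for all $n\ge t\ge t_0$, every $n$-vertex graph with at least*
$$(1+\varepsilon)\Big((t-2)n-\binom{t-1}{2}\Big)$$
*edges contains a strong immersion of $K_t$. In particular, $\operatorname{imm}(t)=(2+o(1))t$.*

**Theorem 2.** *Every graph with no strong immersion of $K_t$ has chromatic number at most $(3/2+o(1))t$.*

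**Theorem 3.** *For every integer $u\ge1$ there is a graph with minimum degree $46u-1$ and no immersion of $K_{45u}$.*

Already the case $u=1$, a graph on 144 vertices, answers the question of Dvořák and Yepremyan.

### Method

We build on an idea from the work of Gil Fernández, Hyde, Liu, Pikhurko and Wu [9] on balanced clique subdivisions. They pass to an $n$-vertex sublinear expander whose expansion is measured at the scale of the degree $d$. The cost of a connection then depends only on $n/d$, and grows much more slowly than $n/d$. Once $n/d$ exceeds a large constant, there is spare room for all connections, provided they spread out quickly from the branch vertices. Only the dense case $n=O(d)$ remains.

To obtain a sharp constant we add three ingredients.

1. We extract an expander that also satisfies a sharp cut inequality (Section 3).
2. We replace the tree-like "units" of [9] by random walks. This lets a branch vertex use almost all of its edges (Section 4).
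3. In the dense case we choose the branch vertices at random. The cut inequality gives asymptotically just enough capacity to route all missing pairs (Section 5).

## 2. Tools

For a vertex set $S$, let $e(S)$ and $\partial S$ be the numbers of edges inside $S$ and leaving $S$. Let $\operatorname{vol}(S)=\sum_{v\in S}\deg v$. For real $d>0$, put
$$\phi_d(n)=\sum_{i=0}^{n-1}\min\{i,d\}.$$
For integers $n\ge d$,
$$\phi_d(n)=dn-\binom{d+1}2=\binom n2-\binom{n-d}2. \tag{1}$$

Strong immersion is transitive, as one sees by concatenating paths and removing cycles. By the next lemma, it therefore suffices to immerse an almost complete graph.

**Lemma 4.** *Let $0<\sigma<1/7$, and let $m\ge1/\sigma$ be an integer. A graph with at most $m$ vertices and at least $(1-\sigma^2)m^2/2$ edges strongly immerses a clique of order at least $(1-7\sigma)m$.*

*Proof.* Add isolated vertices to make the order $m$. Since $\sum_v(m-\deg v)\le\sigma^2m^2$, at most $\sigma m$ vertices have $m-\deg v>\sigma m$. Discard them; they include the added vertices. Split the rest into a set $R$ of size $\lceil5\sigma m\rceil$ and a set $T$ of size at least $(1-7\sigma)m$.

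For each nonadjacent pair $x,y\in T$ in turn, choose a path $xzy$ with $z\in R$ whose edges are unused. Each of $x,y$ has at most $\sigma m$ non-neighbours and is an end of at most $\sigma m$ earlier paths. So at most $4\sigma m$ choices of $z$ are excluded, and the process succeeds. ∎

Besides max-flow min-cut and standard concentration inequalities, we use two published theorems.

**Theorem A (Frieze and Kannan [7]).** *For every $\gamma>0$ there is $m_0$ with the following property. Every $n$-vertex graph has a vertex partition $V_1,\dots,V_m$ with $m\le m_0$, and numbers $\rho_{ij}\in[0,1]$, such that all disjoint vertex sets $S,T$ satisfy*
$$\Big|e(S,T)-\sum_{i,j}\rho_{ij}|S\cap V_i||T\cap V_j|\Big|\le\gamma n^2.$$

**Theorem B (Kahn [12]).** *For every $L$ and $\eta>0$ there is $\alpha>0$ with the following property. Give nonnegative weights, of total $W$, to the edges of a hypergraph whose edges have size at most $L$. Suppose that each vertex lies in edges of total weight at most $1$, and each pair of distinct vertices lies in edges of total weight at most $\alpha$. Then there is a matching of size at least $(1-\eta)W$.*

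## 3. An expander with sharp cuts

Let $d\ge2$ be an integer and let $0<\beta\le1$. A graph $H$ on $n>d$ vertices is a *$(d,\beta)$-core* if the following hold.

**(a)** $\delta(H)\ge d$, $e(H)\ge\phi_d(n)$, and $e(S)\le2d|S|$ for every $S$.

**(b)** $\partial S\ge\frac d2\min\{|S|,\,n-|S|,\,d,\,n-d\}$ for every $S$.

**(c)** If $n\ge2d$ and $1\le|S|\le n/2$, then $\partial S\ge\frac{\beta}{100}\,d|S|\min\{1,(d/|S|)^{1/8}\}$.

The next proof combines Mader's minimal-subgraph argument [17] with the slowly increasing density function of Komlós and Szemerédi [13].

**Lemma 5.** *If $e(G)>\phi_{(1+\beta)d}(|G|)$, then $G$ has a subgraph that is a $(d,\beta)$-core.*

*Proof.* Define
$$w(x)=\begin{cases}x,&0\le x\le d,\\ d+\beta d\big(1-(d/x)^{1/8}\big),&x\ge d,\end{cases}
\qquad \Phi(n)=\sum_{i=0}^{n-1}w(i).$$
The function $w$ is increasing, and $\min\{x,d\}\le w(x)\le\min\{x,(1+\beta)d\}$. The hypothesis implies that $|G|>d$ and $e(G)\ge\Phi(|G|)$.

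Choose a subgraph $H$ with $n>d$ vertices and at least $\Phi(n)$ edges, with $n$ minimum. Delete edges so that $e(H)=\lceil\Phi(n)\rceil\le2dn$.

Every proper subset $S$ of $V(H)$ has $e(S)\le\Phi(|S|)\le 2d|S|$. For $|S|>d$ this follows from minimality, and for $|S|\le d$ it holds because $\Phi(|S|)=\binom{|S|}2$. Hence, for $1\le s=|S|\le n/2$,
$$\partial S\ge c(s):=\Phi(n)-\Phi(s)-\Phi(n-s)=\sum_{i=0}^{s-1}\big(w(n-s+i)-w(i)\big).$$
In this range $c(s)-c(s-1)=w(n-s)-w(s-1)\ge0$. For $s\le\min\{d,n-d\}$ we have
$$c(s)\ge ds-\binom s2\ge \frac{ds}2.$$
Taking $s=1$ gives $\delta(H)\ge d$, which completes (a). Since $\min\{d,n-d\}\le n/2$, the monotonicity of $c$ gives (b).

For $s\le d$, property (c) follows from (b). Suppose that $d<s\le n/2$. Every term in the sum for $c(s)$ is nonnegative. At least $s/3$ terms have $i\ge s/2$, and each of these is at least
$$w(3s/2)-w(s)=\beta d\,(d/s)^{1/8}\big(1-(2/3)^{1/8}\big)\ge\frac{\beta d}{25}(d/s)^{1/8}.$$
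This proves (c). ∎

## 4. Large cores

In this section $H$ is a $(d,\beta)$-core on $n\ge2d$ vertices, and implicit constants depend only on $\beta$. Put $M=2e(H)$, so that $dn\le M\le4dn$.

We first restate (c) in terms of volume. For $x\ge1$,
$$\operatorname{vol}(S)\le\min\{M/2,\,xd^2\}\quad\Longrightarrow\quad \partial S\ge\frac{\beta}{500}x^{-1/8}\operatorname{vol}(S). \tag{2}$$
Indeed, let $T$ be whichever of $S$ and its complement has fewer vertices. Then $|T|\le|S|\le xd$, so (c) gives $d|T|\le100x^{1/8}\partial S/\beta$. By (a), $\operatorname{vol}(S)\le\operatorname{vol}(T)\le4d|T|+\partial S$, and (2) follows.

The *lazy walk* stays put with probability $1/2$ and otherwise moves to a uniformly random neighbour. For $f:V(H)\to\mathbb R$, write
$$\|f\|^2=\sum_v\deg(v)f(v)^2,\qquad \mathcal E(f)=\sum_{vv'\in E(H)}(f(v)-f(v'))^2.$$
The next lemma uses the standard passage from isoperimetry to heat-kernel decay (compare [10]).

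**Lemma 6.** *Start a lazy walk at a uniformly random neighbour of a vertex $a$. Let $\mu_i$ be its law after $i$ steps, and let $f_i(v)=\mu_i(v)/\deg v$. Then*
$$\|f_i-1/M\|=O\big(d^{-1}(i+1)^{-2}\big).$$

*Proof.* Put $z_i=\|f_i-1/M\|^2$. The degree-weighted mean of $f_i$ is $1/M$, so $z_0\le\|f_0\|^2\le d^{-2}$.

We have $f_{i+1}=Pf_i$, where $P$ is the transition operator. It is self-adjoint for the degree-weighted inner product and has spectrum in $[0,1]$. Thus $I-P^2\succeq I-P$, which gives
$$z_i-z_{i+1}\ge\tfrac12\mathcal E(f_i). \tag{3}$$

Fix $i$ with $z:=z_i>0$, and write $f=f_i$. Choose $\nu\ge0$ so that $\{f>\nu\}$ and $\{f<\nu\}$ both have volume at most $M/2$. Then $\nu M/2\le1$.

Since $\|f-\nu\|^2\ge z$, one of the functions $(f-\nu)_+$ and $(\nu-f)_+$, say $h$, has $\|h\|^2\ge z/2$. In either case $\sum_v\deg(v)h(v)\le1$.

Let $g=(h-z/8)_+$. Pointwise, $g^2\ge h^2-zh/4$, so $\|g\|^2\ge z/4$. The support of $g$ has volume at most $\min\{M/2,8/z\}$. Apply (2) to the level sets of $g^2$ with $x=8/(d^2z)\ge1$, and put $\kappa=\beta x^{-1/8}/500$. Integrating over the levels and using Cauchy–Schwarz,
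$$\kappa\|g\|^2\le\sum_{vv'\in E(H)}|g(v)^2-g(v')^2|\le\sqrt{2\mathcal E(g)}\,\|g\|.$$
Therefore $\mathcal E(f)\ge\mathcal E(g)\ge\kappa^2z/8$.

Set $y_i=d^2z_i\le1$. By (3), $y_{i+1}\le y_i(1-cy_i^{1/4})$ for a constant $c=c(\beta)\in(0,1)$. So $y_{i+1}^{-1/4}\ge y_i^{-1/4}+c/4$ whenever $y_{i+1}>0$. It follows that $y_i\le(1+ci/4)^{-4}$ for all $i$. ∎

**Proposition 7.** *For every $\beta\in(0,1]$ and $\sigma\in(0,1/7)$ there is $K$ such that every $(d,\beta)$-core with $d\ge K$ and $n\ge Kd$ strongly immerses a clique of order at least $(1-7\sigma)d$.*

*Proof.* Put $r=n/d$ and $\ell=2\lceil r^{1/3}\rceil$. We draw two consequences of Lemma 6.

**Mixing.** Let $\pi(v)=\deg(v)/M$. For $i\ge\ell/2$, Cauchy–Schwarz gives
$$\sum_v|\mu_i(v)-\pi(v)|\le\sqrt M\,\|f_i-1/M\|=O(r^{-1/6}).$$
A lazy walk from a fixed vertex makes its first move within $\ell/2$ steps with probability $1-2^{-\ell/2}$. That move is to a uniformly random neighbour. So after $\ell$ steps its law is within $O(r^{-1/6})$ of $\pi$ in total variation. Consequently, $\ell$-step lazy walks from any two vertices can be coupled to end at the same vertex with probability $1-O(r^{-1/6})$.

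**Spreading.** Let $\tau_a(e)$ be the expected number of traversals of $e$ in the first $\ell$ steps of the walk in Lemma 6. Then $\tau_a(vv')=\sum_{i<\ell}(f_i(v)+f_i(v'))/2$. By the triangle inequality,
$$\Big(\sum_e\tau_a(e)^2\Big)^{1/2}\le\sum_{i<\ell}\|f_i\|\le O(1/d)+\frac{\ell}{\sqrt M}=O(1/d). \tag{4}$$

**Construction.** Choose vertices $a_1,\dots,a_d$ independently and uniformly. Independently for each $i$, choose a uniformly random injection $j\mapsto x_{ij}$ from $[d]\setminus\{i\}$ to $N(a_i)$.

Given these choices, independently for each unordered pair $\{i,j\}$, run coupled $\ell$-step lazy walks from $x_{ij}$ and $x_{ji}$. Let $Q_{ij}$ be the edge $a_ix_{ij}$ followed by the walk from $x_{ij}$. The conditional law of $Q_{ij}$ depends only on $a_i$ and $x_{ij}$.

Call $Q_{ij}$ *bad* if one of the following events occurs.

1. *It ends at a different vertex from $Q_{ji}$.* This has probability $O(r^{-1/6})$.

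2. *It contains $a_{i'}$ for some $i'\ne i$.* Each such $a_{i'}$ is uniform and independent of $Q_{ij}$. So the probability is at most $d(\ell+2)/n=O(r^{-2/3})$.

3. *It shares an edge with some $Q_{i'j'}$, where $i'\ne i$ and $\{i',j'\}\ne\{i,j\}$.* These two walks are independent. At each time, $Q_{i'j'}$ is at $v$ with probability at most $\deg(v)/(dn)$, since this holds initially and is preserved by ordinary and lazy steps. Each step therefore uses a given edge with probability at most $2/(dn)$. Summing over $i',j'$ bounds the probability by $2d^2(\ell+1)^2/(dn)=O(r^{-1/3})$.

4. *It shares an edge with some $Q_{ij'}$, where $j'\ne j$.* Given $a_i=a$, these walks are distributed as two independent copies conditioned on having different first edges. The conditioning event has probability at least $1/2$. By (4) and Cauchy–Schwarz, they share an edge with probability at most
$$2\Big(\sum_e\tau_a(e)^2+\frac2{\deg a}\sum_{e\ni a}\tau_a(e)\Big)=O(d^{-3/2}).$$
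Summing over $j'$ gives $O(d^{-1/2})$.

Call $\{i,j\}$ *good* if neither $Q_{ij}$ nor $Q_{ji}$ is bad. If $K$ is large, some outcome has at least $(1-\sigma^2)d^2/2$ good pairs.

The vertices $a_i$ whose indices occur in good pairs are distinct. For each good pair, $Q_{ij}\cup Q_{ji}$ contains an $a_i$–$a_j$ path avoiding every other $a_{i'}$. These paths are pairwise edge-disjoint. Thus $H$ strongly immerses the graph formed by the good pairs, and Lemma 4 finishes the proof. ∎

## 5. Small cores

Here we find a fractional routing and then round it, in the spirit of Haxell and Rödl [11].

**Proposition 8.** *Fix $K$ and $\sigma\in(0,1/7)$. If $d$ is sufficiently large, every $(d,\beta)$-core $H$ on $n\le Kd$ vertices strongly immerses a clique of order at least $(1-7\sigma)d$.*

*Proof.* If $n\le(1+\sigma^2)d$, then $e(H)\ge dn/2\ge(1-\sigma^2)n^2/2$, and Lemma 4 applies directly.

Otherwise $p=d/n$ and $q=1-p$ are bounded away from zero. All estimates below are as $d\to\infty$. They are uniform, and depend only on $K$ and $\sigma$.

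**Step 1: the branch vertices.** Take a partition $V_1,\dots,V_m$ from Theorem A, with $\gamma\to0$ so slowly that $m\le\log n$. Choose a uniformly random $d$-set $A\subseteq V(H)$. Let $B=V(H)\setminus A$, and let $J$ be the complement of $H[A]$.

By (1) and (a), $H$ has at most $\binom{n-d}2$ non-edges. The variance of $e(J)$ is $O(n^3)$. By Chebyshev's and Hoeffding's inequalities, we may fix $A$ so that

- $e(J)\le p^2\binom{n-d}2+o(n^2)$;
- $\big||U\cap A|-p|U|\big|\le n^{2/3}$ whenever $U$ is a part $V_i$ or the neighbourhood of a vertex.

Put $k=\lfloor qd-n^{2/3}\rfloor=\Theta(n)$. Since $p(n-d)=qd$ and $\delta(H)\ge d$,
$$e(J)\le(1+o(1))k^2/2,\qquad \Delta(J)\le(1+o(1))k. \tag{5}$$
Every $a\in A$ has at least $k$ neighbours in $B$. Fix a set $X_a$ of exactly $k$ of them.

We claim that every $S\subseteq B$ satisfies
$$e(S,B\setminus S)\ge\frac k2\min\{|S|,\,|B|-|S|,\,k,\,|B|-k\}-o(n^2). \tag{6}$$
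To see this, choose $S^*\subseteq V(H)$ with
$$|S^*\cap V_i|=\min\{|V_i|,\lfloor|S\cap V_i|/q\rfloor\}\quad\text{for every }i.$$
Then $q|S^*\cap V_i|$ and $q|V_i\setminus S^*|$ are within $O(n^{2/3})$ of $|S\cap V_i|$ and $|(B\setminus S)\cap V_i|$, respectively. Applying Theorem A to both cuts gives
$$e(S,B\setminus S)=q^2\,\partial S^*+o(n^2).$$
Now (6) follows from (b), because $q|S^*|=|S|+o(n)$, $qn=|B|$ and $qd=k+o(n)$.

**Step 2: a large flow for each missing pair.** Fix $ab\in E(J)$, and put $h=\lfloor k/2\rfloor$. Form a network on $B\cup\{a,b\}$. Give capacity $h$ to each arc from $a$ to $X_a$ and each arc from $X_b$ to $b$. Give each edge of $H[B]$ capacity $1$ in both directions.

The cut with source side $\{a\}\cup S$ has capacity
$$hk-h\big(|X_a\cap S|-|X_b\cap S|\big)+e(S,B\setminus S).$$
Since $X_a$ and $X_b$ are $k$-subsets of $B$,
$$|X_a\cap S|-|X_b\cap S|\le\min\{|S|,\,|B|-|S|,\,k,\,|B|-k\}.$$
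By (6), there is an integer $N=(1-o(1))k^2/2$, independent of $ab$, such that every cut has capacity at least $N$.

Take an integral $a$–$b$ flow of value $N$ and cancel its directed cycles. View it as an acyclic directed multigraph $D_{ab}$, with one arc for each unit of flow on an edge. An edge of $H[B]$ occurs at most once in $D_{ab}$, and an edge at $a$ or $b$ occurs at most $h$ times.

Let $P_{ab}$ be the random path that starts at $a$ and repeatedly follows a uniformly random outgoing arc until it reaches $b$. By flow conservation and induction along a topological order, each individual arc is used with probability exactly $1/N$.

By (5), every edge $e$ of $H$ therefore satisfies
$$\sum_{ab\in E(J)}\Pr(e\in P_{ab})\le1+o(1). \tag{7}$$
Indeed, the sum is at most $e(J)/N$ if $e$ lies in $B$. It is at most $\Delta(J)h/N$ if $e$ joins $A$ to $B$, and it is zero if $e$ lies in $A$.

**Step 3: rounding.** Let $\eta=\sigma^2/4$. The expected length of $P_{ab}$ is at most $2+n^2/N=O(1)$. Choose a constant $L$ so that its length exceeds $L$ with probability at most $\eta/2$.

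Call an $a$–$b$ path of $D_{ab}$ *admissible* if it has length at most $L$ and each internal vertex has out-degree at least $\sqrt n$ in $D_{ab}$. The probability that $P_{ab}$ visits a vertex of $B$ with smaller out-degree is at most $n^{3/2}/N=o(1)$. So $P_{ab}$ is admissible with probability at least $1-\eta$.

Define a hypergraph with vertex set $E(J)\cup E(H)$. For each $ab\in E(J)$ and each admissible path $P$, viewed as a path of $H$, include the hyperedge $\{ab\}\cup E(P)$ with weight $(1-\eta)\Pr(P_{ab}=P)$.

The total weight is at least $(1-\eta)^2e(J)$. Each element of $E(J)$ receives weight at most $1$. By (7), so does each element of $E(H)$ when $d$ is large. We check that every pair of distinct elements receives weight $O(n^{-1/2})$.

- Two elements of $E(J)$ never occur together.
- An element of $E(J)$ and an edge of $H$ receive weight at most $h/N=O(1/n)$.
- Two $A$–$B$ edges occur together for at most one pair $ab$. They receive weight at most $h/N$.
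- An $A$–$B$ edge and an edge inside $B$ receive weight at most $\Delta(J)/N=O(1/n)$.
- Let $e,e'$ lie inside $B$, and fix $ab$. Since $D_{ab}$ is acyclic, they occur in the same order on every path containing both, say with $e$ first. If some admissible path contains both, the tail of $e'$ has out-degree at least $\sqrt n$. The Markov property then gives $\Pr(e,e'\in P_{ab})\le1/(N\sqrt n)$. Summing over $ab$ gives $O(n^{-1/2})$.

By Theorem B there is a matching of size at least $(1-\eta)^3e(J)$. It gives edge-disjoint paths, with interiors in $B$, for all but $3\eta\,e(J)$ of the pairs in $E(J)$.

Together with the edges of $H[A]$, these paths strongly immerse a graph on $d$ vertices with at least
$$(1-3\eta)\binom d2\ge(1-\sigma^2)\frac{d^2}2$$
edges. Apply Lemma 4. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Choose $\beta\in(0,1]$ and $\sigma\in(0,1/7)$ with $(1+\beta)/(1-7\sigma)<1+\varepsilon$. Take $K$ from Proposition 7. Put $d=\lceil t/(1-7\sigma)\rceil$ and $D=(1+\beta)d$.

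For large $t$ we have $D<(1+\varepsilon)(t-2)$. So a graph $G$ as in the theorem satisfies
$$\phi_D(n)\le\frac{D}{t-2}\,\phi_{t-2}(n)<(1+\varepsilon)\phi_{t-2}(n)\le e(G).$$
By Lemma 5, $G$ contains a $(d,\beta)$-core. Apply Proposition 7 if the core has at least $Kd$ vertices, and Proposition 8 otherwise. We obtain a strong immersion of a clique of order at least $(1-7\sigma)d\ge t$.

This gives $\operatorname{imm}(t)\le(2+o(1))t$. The construction in Section 1, with $n\to\infty$, gives $\operatorname{imm}(t)\ge2t-4$. ∎

*Proof of Theorem 2.* We use the Kempe-chain argument of [1, 8]. Pass to a vertex-critical subgraph $G$ with the same chromatic number, say $k+1$. By Theorem 1, $G$ has a vertex $v$ of degree at most $(2+o(1))t$.

Colour $G-v$ properly with $k$ colours. Every colour appears on $N(v)$, so at least $2k-\deg v$ colours appear there exactly once. For each such colour $i$, let $v_i$ be the neighbour of $v$ with colour $i$.

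Any two of these vertices $v_i,v_j$ are joined by a path using only colours $i$ and $j$. Otherwise we could swap these colours on the two-coloured component containing $v_i$, and then give $v$ colour $i$. These paths are pairwise edge-disjoint, and each avoids the other selected vertices. So they form a strong clique immersion.

Hence $2k-\deg v<t$, and $k\le(3/2+o(1))t$. ∎

## 7. Proof of Theorem 3

Put $s=2u$ and $t=45u=22.5s$. A *block* consists of

- a clique $B=B_1\cup\dots\cup B_4$, with parts of size $5s$;
- an independent set $A=A_1\cup\dots\cup A_4$, with parts of size $s$;
- all edges between $B_i$ and $A_j$ for $i\ne j$.

Take three disjoint blocks, and join every two $A$-vertices that lie in different blocks.

A $B$-vertex has degree $(20s-1)+3s=46u-1$. An $A$-vertex has $15s$ neighbours in its own block and $8s$ outside it, so its degree is $46u$. The minimum degree is therefore $46u-1$.

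Suppose that there is a $K_t$-immersion with branch set $T$. Since its paths are edge-disjoint, every vertex set $S$ satisfies
$$|S\cap T|\,|T\setminus S|\le\partial S. \tag{8}$$

Some block $A\cup B$ contains $xs$ branch vertices with $x\ge7.5$. Exactly $32s^2$ edges leave this block, so (8) gives $x(22.5-x)\le32$. This fails on the interval $[7.5,\,20.5]$, so $x>20.5$.

For this block, write $|T\setminus B|=zs$ and $|T\cap A|=ys$. Then $y\le z$. Since $|B|=20s$ and $|A|=4s$,
$$2.5\le z\le4+(22.5-x)<6.$$

Let $S=B\cup(A\setminus T)$. An edge leaving $S$ either joins $B$ to $A\cap T$, or joins $A\setminus T$ to another block. Hence
$$\partial S=\big(15y+8(4-y)\big)s^2\le(32+7z)s^2.$$
By (8), $z(22.5-z)\le32+7z$, that is, $z(15.5-z)\le32$. But $z(15.5-z)$ is increasing on $[2.5,\,6]$ and equals $32.5$ at $z=2.5$. This is a contradiction. ∎

## 8. What remains open

We do not know whether the factor $1+\varepsilon$ in Theorem 1 can be replaced by a single extra edge. The least minimum degree that forces a $K_t$-immersion now lies between $(46/45-o(1))t$ and $(2+o(1))t$. The colouring conjectures of [1, 14] remain open. Theorem 3 shows that a minimum-degree bound alone cannot prove them, even asymptotically.
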